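# Shapes of number fields of every degree, and a new lower bound for the number of $S_n$-fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhargava and Harron proved that the shapes of rings of integers of $S_n$-fields equidistribute for $n\le5$, and Yifrach refined this from shapes to grids. We prove that in every degree $n\ge5$ and every signature the shapes and grids are dense. They equidistribute when fields are ordered by the height of a defining polynomial whose index is a large squarefree integer. The same dynamical input improves the lower bound for the number of $S_n$-fields of discriminant at most $X$. The known exponents were $\frac12+\frac1n+O(n^{-2})$. We obtain $\frac12+\frac3{2n-4}-\varepsilon$ for all large $n$ and all large $X$, and a new record along a sequence of $X$ for every $n\ge6$.

## 1. Introduction

An *$S_n$-field* is a number field $K$ of degree $n$ whose normal closure has group $S_n$. We write $D_K$ for its discriminant and count fields up to isomorphism. Throughout, $n\ge5$, the signature $(r,s)$ is fixed, and $A=\mathbb R^r\times\mathbb C^s$.

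### Shapes and grids

For a real vector space $W$, let $\mathcal X(W)$ be the space of lattices in $W$ up to scaling. A *marking* of $K$ is an algebra isomorphism $\sigma:K\otimes\mathbb R\to A$. It gives a lattice $\sigma(\mathcal O_K)/\mathbb Z$ in the Euclidean space $A/\mathbb R$. The *shape* of $K$ is this lattice up to scaling and isometry.

Let $\mathcal Y$ be the space of pairs $(\Lambda,\chi)$ up to positive scaling, where $\Lambda\subset A/\mathbb R$ is a lattice and $\chi\in\operatorname{Hom}(\Lambda,\mathbb R/\mathbb Z)$. It is a torus bundle over $\mathcal X(A/\mathbb R)$. Each of these spaces has a Haar probability measure.

Fix a linear functional $\lambda:A\to\mathbb R$ with $\lambda(1)=1$ and $\lambda\ne\frac1n\operatorname{Tr}$. The *grid* of a marked field is
$$(\sigma(\mathcal O_K)/\mathbb Z,\ \lambda\bmod1)\in\mathcal Y .$$
This is Yifrach's invariant $q_E(K)$ for $E=\ker\lambda$. The functional $\frac1n\operatorname{Tr}$ must be excluded, because its character is $n$-torsion.

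When $S_n$-fields are ordered by discriminant, their shapes equidistribute for $n=3$ (Terr [Te]) and for $n=4,5$ (Bhargava–Harron [BH]). Bhargava and Harron conjectured the same for all $n$. Yifrach [Y] treated grids for $n\le5$. These proofs use parametrizations of rings of rank at most five. For $n\ge6$ the literature treats special families, such as pure fields [JKRR, ND]. To our knowledge, even density of shapes was not known for any $n\ge6$.

**Theorem A.** *Let $U$ be a nonempty open set of shapes. For large $X$ there are $\gg_U X^{\frac12+\frac1{n-1}}$ $S_n$-fields of signature $(r,s)$ with squarefree discriminant, $|D_K|\le X$, and shape in $U$. The same holds for grids of marked fields and nonempty open sets $U\subset\mathcal Y$. In particular, shapes and grids are dense.*

This follows from an equidistribution theorem. The *height* of an integral binary form $f$ is the largest absolute value of its coefficients. If $f$ is irreducible and defines the field $K$, its discriminant is $\Delta(f)=m^2D_K$ for a positive integer $m$, the *index* of $f$. Let $\mathcal K_m(H)$ be the set of $S_n$-fields of signature $(r,s)$ defined by some form of height at most $H$ and index $m$.

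**Theorem B.** *For squarefree $m$ we have $|\mathcal K_m(H)|\sim c_mH^{n+1}$ as $H\to\infty$, with $c_m>0$. The grids of these fields, averaged over markings, have a limiting probability distribution $\mu_m$. As $m\to\infty$ through squarefree integers, $\mu_m$ converges weakly to Haar measure on $\mathcal Y$. Consequently the same holds for shapes. All of this remains true if only fields of squarefree discriminant are kept.*

### Counting fields

Let $N(X)$ be the number of $S_n$-fields of signature $(r,s)$ with $|D_K|\le X$. Conjecturally $N(X)\asymp X$. For $n\ge6$, counting all signatures together, the known lower bounds have the following exponents.

- $\frac12+\frac1{n^2}$, by Ellenberg–Venkatesh [EV].
- $\frac12+\frac1n$ and then $\frac12+\frac1{n-1}$, by Bhargava–Shankar–Wang [BSW1, BSW2].
- A further gain of size $O(n^{-3})$, by Patil [P1].
- $\frac12+\frac1{n-4/3}-\varepsilon$ along a sequence $X\to\infty$, by Patil [P2].

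Put $\kappa_n=\max\{(2n-4)/3,\lceil n/2\rceil\}$. Thus $\kappa_n=(2n-4)/3$ for $n=8$ and for $n\ge10$.

**Theorem C.** (a) *For every $n\ge6$,*
$$\limsup_{X\to\infty}\frac{\log N(X)}{\log X}\ \ge\ \frac12+\frac1{\kappa_n}.$$
(b) *There is an absolute constant $n_0$ such that, for $n\ge n_0$, every $\varepsilon>0$ and all sufficiently large $X$,*
$$N(X)\ \ge\ X^{\frac12+\frac3{2n-4}-\varepsilon}.$$

| $n$ | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|
| Exponent in [P2] | 0.714 | 0.676 | 0.650 | 0.630 | 0.615 |
| Theorem C(a) | 0.833 | 0.750 | 0.750 | 0.700 | 0.687 |

We do not prove the Bhargava–Harron conjecture itself: Theorem B uses a different ordering and an iterated limit. We make no claim about the shapes of the fields in Theorem C. The constant $n_0$ is effective but large.

### Method

The shapes of forms of index one depend on at most $n$ real parameters, while the space of shapes has dimension $\binom n2-1$. The missing freedom is arithmetic. The maximal order of a form of index $m$ corresponds to a sublattice of index $m$ in $\operatorname{Sym}^{n-2}\mathbb Z^2$. The distribution of this sublattice is $\mathrm{SL}_2(\mathbb Z)$-invariant, and a theorem of Benoist and Quint forces it to equidistribute.

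The same theorem, applied in $\operatorname{Sym}^n$, shows that the lattices of forms with a node at a prime $p$ are usually well balanced. We can therefore impose a node at a prime of size nearly $H^{(n+1)/3}$ on forms of height $H$. This imitates the construction of $n$-gonal curves from nodal models (Segre; Arbarello–Cornalba [AC]). Such forms and their rings are the "weakly divisible" ones of [BSW1, P1]. It then remains to show that the resulting fields are mostly distinct.

## 2. Binary forms and orders

Let $V_d$ be the space of binary forms of degree $d$, and write $f(x)=f(x,1)$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $f^\gamma(x,y)=f(ax+by,cx+dy)$. Let $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Implied constants may depend on $n$ unless stated otherwise.

Let $f=a_0x^n+\dots+a_ny^n\in V_n(\mathbb Z)$ be irreducible over $\mathbb Q$, with root $\theta$, and let $K=\mathbb Q(\theta)$. Write
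$$\frac{f(x)}{x-\theta}=\sum_{j=0}^{n-1}b_jx^j,\qquad b_j=a_0\theta^{n-1-j}+\dots+a_{n-1-j}.$$
Then $1,b_0,\dots,b_{n-2}$ is a basis of an order $R_f$ of discriminant $\Delta(f)$. Its structure constants are integer polynomials in the $a_i$, and its isomorphism class is $\mathrm{GL}_2(\mathbb Z)$-invariant (Birch–Merriman, Nakagawa; see [Wo]). The index of $f$ is $[\mathcal O_K:R_f]$.

Multiplying $f$ by an integer $c$ multiplies its index by $|c|^{n-1}$, so forms of squarefree index are primitive. If $f$ is primitive, Gauss's lemma shows that the denominator ideal of $\theta$ in $\mathcal O_K$ has norm $|a_0|$.

Let $K^0$ be the trace-zero subspace. For an order $R$, let $R^*\subset K^0$ be the lattice dual to $R/\mathbb Z$ under the trace pairing. Euler's formula states that
$$\operatorname{Tr}\big(b_j\theta^i/f'(\theta)\big)=\delta_{ij}\qquad(0\le i,j\le n-1).$$
Since $b_{n-1}=a_0$, it shows that
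$$\phi_f:V_{n-2}(\mathbb Q)\to K^0,\qquad h\mapsto h(\theta)/f'(\theta),$$
is an isomorphism taking $V_{n-2}(\mathbb Z)$ to $R_f^*$. Hence
$$L_f:=\phi_f^{-1}(\mathcal O_K^*)\subset V_{n-2}(\mathbb Z)$$
has index equal to the index of $f$.

Give $f^\gamma$ the root $\gamma^{-1}\theta$. The chain rule gives
$$\phi_{f^\gamma}(h^\gamma)=(\det\gamma)^{-1}\phi_f(h)\qquad(\gamma\in\mathrm{GL}_2(\mathbb Q)).\tag{1}$$
In particular, $L_{f^\gamma}=(L_f)^\gamma$ for $\gamma\in\Gamma$.

The next lemma is an arithmetic analogue of Castelnuovo's genus bound.

**Lemma 2.1.** *Let $f,g\in V_n(\mathbb Z)$ be primitive and irreducible, of height at most $H$, with roots $\theta,\eta\in K$. Suppose $\eta\notin\mathrm{PGL}_2(\mathbb Q)\theta$. Then every order $R$ containing $R_f$ and $R_g$ satisfies $|\operatorname{disc}R|\ll H^{2\lceil n/2\rceil}$.*

*Proof.* The elements $\theta^k$ and $\eta\theta^k$, for $0\le k\le\lfloor n/2\rfloor$, are linearly dependent. So $\eta=P(\theta)/Q(\theta)$ with $P,Q\in\mathbb Q[x]$ coprime and $d:=\max(\deg P,\deg Q)\le n/2$. By hypothesis $d\ge2$. Put $i=d-1$ and $j=\lceil n/d\rceil-1$. Since $d+n/d\le2+n/2$, we have $i+j\le\lceil n/2\rceil$.

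Because $[\mathbb Q(x):\mathbb Q(P/Q)]=d$, the polynomials $x^kP^lQ^{j-l}$ with $0\le k\le i$ and $0\le l\le j$ are linearly independent. They therefore span all polynomials of degree less than $d(j+1)$. As $d(j+1)\ge n$, the corresponding monomials $\theta^k\eta^l$ contain a basis of $K$.

Put $I=R+R\theta$ and $J=\sum_{k=0}^{n-1}Rb_k$. We have $b_{k-1}-\theta b_k=a_{n-k}$, where $b_{-1}=b_n=0$. Hence $IJ\subset R$, and $IJ$ contains every coefficient of $f$. So $IJ=R$. Thus $I$ is locally principal, and
$$[I:R]=[I\mathcal O_K:\mathcal O_K]=|a_0|.$$
The same holds for $I'=R+R\eta$ and the leading coefficient $a_0'$ of $g$.

The lattice $I^iI'^j$ contains our basis of monomials. Comparing determinants gives
$$\frac{|\operatorname{disc}R|^{1/2}}{|a_0|^i|a_0'|^j}\ll\prod_{\sigma:K\to\mathbb C}\max(1,|\sigma\theta|)^i\max(1,|\sigma\eta|)^j .$$
The Mahler measures of $f$ and $g$ are $O(H)$, so $|\operatorname{disc}R|^{1/2}\ll H^{i+j}$. ∎

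We say that a form *has a triple root modulo* a prime $\ell$ if its reduction is divisible by the cube of a linear form over $\overline{\mathbb F}_\ell$. This includes the case where the reduction is zero.

**Lemma 2.2.** *Let $f,g\in V_n(\mathbb Z)$ be primitive and irreducible, with roots $\theta$ and $\eta\in\mathrm{PGL}_2(\mathbb Q)\theta$. Assume one of the following.*

(i) *Both forms have squarefree index.*

(ii) *Neither form has a triple root modulo any prime.*

*Then $g=\pm f^\gamma$ for some $\gamma\in\mathrm{GL}_2(\mathbb Z)$.*

*Proof.* Write $g=cf^\gamma$, with $c\in\mathbb Q$ and $\gamma$ a primitive integer matrix of determinant $\pm e$, where $e\ge1$. It suffices to prove $e=1$.

(i) Let the indices be $m$ and $m'$. By (1), the elementary divisors of $R_f^*$ relative to $R_g^*$ are $c',c'e,\dots,c'e^{n-2}$ for some rational $c'$. Both lattices contain $\mathcal O_K^*$, so $mR_f^*\subset R_g^*$ and $m'R_g^*\subset R_f^*$. Thus $mc'$ and $m'/(c'e^{n-2})$ are integers, and so $e^{n-2}\mid mm'$. Since $n-2\ge3$, we get $e=1$.

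(ii) By Smith normal form we may assume $g(x,y)=cf(ex,y)$. Suppose $t=v_\ell(e)>0$ for a prime $\ell$. One of the coefficients of $1,x,x^2$ in $f(x)$ is an $\ell$-adic unit, so $v_\ell(c)+2t\ge0$. One of the coefficients of $x^{n-2},x^{n-1},x^n$ in $g(x)$ is a unit, so $v_\ell(c)+(n-2)t\le0$. This contradicts $n\ge5$. ∎

We also use the following finiteness property.

**(F)** If $\Omega\subset V_n(\mathbb R)$ is compact and $\Delta\ne0$ on $\Omega$, then $\Omega^\gamma$ meets $\pm\Omega$ for only finitely many $\gamma\in\mathrm{GL}_2(\mathbb Z)$.

Indeed, such a $\gamma$ maps three uniformly separated points of $\mathbb P^1(\mathbb C)$ to three uniformly separated points, so it lies in a fixed compact set.

## 3. Orbits of lattices of binary forms

Let $d\ge2$. Up to scalars, $V_d$ has a unique $\mathrm{SL}_2$-invariant bilinear form. It is given by
$$B(x^iy^{d-i},x^jy^{d-j})=(-1)^i\,i!\,j!\quad\text{if }i+j=d,$$
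and is zero on other pairs of monomials. For $L\subset V_d(\mathbb Z)$ of finite index, let $c(L)$ be the gcd of the values of $B$ on $L\times L$. Put
$$\delta(L)=|\det(B|_L)|\,/\,c(L)^{d+1}.$$

**Proposition 3.1.** *If $\delta(L_i)\to\infty$, then the uniform probability measure on the finite $\Gamma$-orbit of $L_i$ converges to Haar measure on $\mathcal X(V_d(\mathbb R))$.*

The proof uses two published results.

*Benoist–Quint* [BQ, §1.3]. Let $G=\mathrm{SL}_N(\mathbb R)$ and $\mathcal X=G/\mathrm{SL}_N(\mathbb Z)$. Let $\Gamma'\subset G$ be a finitely generated discrete subgroup with discrete centralizer. Assume that the Zariski closure of $\operatorname{Ad}\Gamma'$ is Zariski connected and semisimple with no compact factor. Let $\mathcal S$ be the set of closed subsets $Y\subset\mathcal X$ whose stabilizer contains $\Gamma'$, is transitive on $Y$, and preserves a $\Gamma'$-ergodic probability measure $\nu_Y$ on $Y$. Suppose $Y_i\in\mathcal S$, and each $Y\in\mathcal S\setminus\{\mathcal X\}$ contains $Y_i$ for only finitely many $i$. Then $\nu_{Y_i}\to\nu_{\mathcal X}$.

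*Dynkin* (see [Ka, Ch. 11]). A proper Lie subalgebra of $\mathfrak{sl}_N(\mathbb C)$ containing an irreducibly acting $\mathfrak{sl}_2$ is that $\mathfrak{sl}_2$, or a copy of $\mathfrak{sp}_N$, $\mathfrak{so}_N$, or $\mathfrak g_2\subset\mathfrak{so}_7$. In each case it preserves a nonzero bilinear form.

*Proof of Proposition 3.1.* Take $N=d+1$, and let $\Gamma'$ be the image of $\Gamma$. It is Zariski dense in the image of $\mathrm{SL}_2$, and its centralizer is finite by Schur's lemma. Its finite orbits belong to $\mathcal S$. So it suffices to show that $\delta$ takes finitely many values on the $L_i$ lying in a given $Y\in\mathcal S\setminus\{\mathcal X\}$.

Let $S$ be the stabilizer of $Y$, with Lie algebra $\mathfrak s\ne\mathfrak{sl}_N$. By Zariski density, the image $\mathfrak h$ of $\mathfrak{sl}_2$ normalizes $\mathfrak s$. Thus $\mathfrak s$ is an ideal of the Lie algebra $\mathfrak s+\mathfrak h$. Since $\mathfrak{sl}_N$ is simple and $N\ge3$, we have $\mathfrak s+\mathfrak h\ne\mathfrak{sl}_N$. By Dynkin's theorem, $\mathfrak s+\mathfrak h$ preserves a nonzero bilinear form, necessarily a multiple of $B$.

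So the identity component $S^\circ$ preserves $B$. Any two of the $L_i$ in the same $S^\circ$-orbit therefore have the same $\delta$. The $S^\circ$-orbits in $Y$ are open and have equal positive measure, so there are finitely many. ∎

For a prime $p$ and $z\in\mathbb P^1(\mathbb F_p)$, choose a primitive integral linear form $l$ whose reduction vanishes at $z$. Let
$$\Lambda_{p,z}=p^2V_n(\mathbb Z)+p\,l\,V_{n-1}(\mathbb Z)+l^2V_{n-2}(\mathbb Z).$$
This is the degree $n$ part of the ideal $(p,l)^2$. It is independent of $l$ and has index $p^3$ in $V_n(\mathbb Z)$.

**Corollary 3.2.** (a) *For squarefree $m$, let $\nu_m$ be any $\Gamma$-invariant probability measure on the sublattices of index $m$ in $V_{n-2}(\mathbb Z)$. As $m\to\infty$, $\nu_m$ converges to Haar measure on $\mathcal X(V_{n-2}(\mathbb R))$.*

(b) *For every large prime $p$, at least $p/2$ of the lattices $\Lambda_{p,z}$ have a basis of forms of height $O(p^{3/(n+1)})$.*

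*Proof.* (a) If $L$ has index $m$, then $\det(B|_L)=m^2\det B$, and $c(L)^{n-1}$ divides this number. As $m$ is squarefree and $n-1\ge3$, it follows that $c(L)\mid\det B$. So $\delta(L)\gg m^2$. Proposition 3.1 then applies to every choice of one orbit for each $m$, and hence to convex combinations of orbits.

(b) The $p+1$ lattices are distinct and form one $\Gamma$-orbit. For $l=x$ the lattice contains $x^2y^{n-2}$ and $x^{n-2}y^2$, so $c(\Lambda_{p,z})\le2(n-2)!$. Thus $\delta\gg p^6$, and the orbit equidistributes. Take a compact set of lattices whose interior has measure greater than $1/2$. Its members, scaled to covolume one, have uniformly bounded bases. ∎

## 4. Proof of Theorems A and B

### 4.1. The sieve

Call $\mathcal A\subset V_n(\mathbb Z)$ *almost periodic* if, for every $\varepsilon>0$, it differs from a finite union of residue classes by a set of upper density less than $\varepsilon$. Such a set has a density $d(\mathcal A)$, and
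$$H^{-n-1}|\mathcal A\cap H\Omega|\to d(\mathcal A)\operatorname{vol}(\Omega)\tag{2}$$
for every bounded Jordan measurable $\Omega$.

By [BSW2, Theorem 5], only $o(H^{n+1})$ forms of height at most $H$ have $\ell^2\mid\Delta(f)$ for some prime $\ell>H^{1/2}$. For a single prime, the condition $\ell^2\mid\Delta(f)$ is periodic modulo $\ell^2$ and has density $O(\ell^{-2})$. Consequently
$$\{f:\ \ell^2\mid\Delta(f)\text{ for some prime }\ell>Z\}\quad\text{has upper density }O(1/Z).\tag{3}$$

Fix a squarefree $m$. Let $\mathcal F_m$ be the set of forms with group $S_n$ and index $m$. For a group $M\subset\mathbb Q^n$ containing $\mathbb Z^n$ with index $m$, let $\mathcal F(M)\subset\mathcal F_m$ consist of the forms for which $\mathcal O_K$, written in the basis $1,b_0,\dots,b_{n-2}$, equals $M$. These finitely many sets partition $\mathcal F_m$. By Euler's formula, $L_f$ is constant on each of them.

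For the squarefree version of Theorem B, we also require $D_K$ to be squarefree in these definitions.

**Lemma 4.1.** *Each $\mathcal F(M)$ is almost periodic, and $d(\mathcal F_m)>0$.*

*Proof.* Put $M_\ell=M\otimes\mathbb Z_\ell$. It is the maximal order $\mathcal O_\ell$ exactly when it is a ring and no lattice $M'$ with $M_\ell\subsetneq M'\subset\ell^{-1}M_\ell$ is a ring. Indeed, if $M_\ell$ is a nonmaximal order, take $j\ge1$ minimal with $\ell^j\mathcal O_\ell\subset M_\ell$, and put $M'=M_\ell+\ell^{j-1}\mathcal O_\ell$.

The structure constants are polynomials in $f$, so this is a congruence condition modulo a power of $\ell$. So is the optional condition $v_\ell(\Delta)\le2v_\ell(m)+1$. For $\ell\nmid m$, both conditions hold whenever $\ell^2\nmid\Delta$. Forms whose group is not $S_n$ have density zero, by Hilbert irreducibility. Now (3) gives almost periodicity, and shows that $d(\mathcal F_m)$ is the product of its local densities.

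These densities are $1-O(\ell^{-2})$ for $\ell\nmid m$, and each is positive. For $\ell\nmid m$, take $f$ irreducible modulo $\ell$. For $\ell\mid m$, take $f$ to be $\ell$-adically close to $x(x-\ell)h(x)$, where $h$ is monic of degree $n-2$ and irreducible modulo $\ell$. ∎

Let $\nu_m(L)$ be the relative density in $\mathcal F_m$ of the forms with $L_f=L$. The group $\Gamma$ preserves volume, so (1) and (2) show that $\nu_m$ is $\Gamma$-invariant. By Corollary 3.2(a),
$$\nu_m\longrightarrow\text{Haar measure}\qquad(m\to\infty).\tag{4}$$

### 4.2. The torus coordinate

Let $\Omega\subset V_n(\mathbb R)$ be a closed cube on which $a_0\Delta\ne0$ and the signature is $(r,s)$. Choose a continuous family of isomorphisms $\mathbb R[x]/(v)\cong A$ for $v\in\Omega$. This marks the field of every irreducible $f\in H\Omega$. It also gives real-analytic functions $\theta(v),b_j(v)\in A$ and isomorphisms $\phi_v:V_{n-2}(\mathbb R)\to A^0$, by the formulas of §2.

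Let $\Phi_v(L)\subset A/\mathbb R$ be the lattice dual to $\phi_v(L)$. Then
$$\Phi_v:\mathcal X(V_{n-2}(\mathbb R))\to\mathcal X(A/\mathbb R)$$
is a homeomorphism preserving Haar measure. For $f=Hv$ we have $\sigma(b_j)=Hb_j(v)$, and the class of $\sigma(\mathcal O_K)/\mathbb Z$ is $\Phi_v(L_f)$.

Write $\mathbf e(t)=e^{2\pi it}$.

**Lemma 4.2.** *Let $(c_0,\dots,c_{n-2})$ be a nonzero real vector, and put $F(v)=\lambda\big(\sum c_jb_j(v)\big)$. For every almost periodic $\mathcal A$ and every continuous function $w$ on $\Omega$,*
$$\sum_{f\in\mathcal A\cap H\Omega}w(f/H)\,\mathbf e\big(HF(f/H)\big)=o(H^{n+1}).$$

*Proof.* We first show that $F$ is not affine. Write $\lambda=\sum u_i\sigma_i$, where the $\sigma_i:A\to\mathbb C$ are the $n$ algebra homomorphisms. By our assumption on $\lambda$, we may suppose $u_1\ne u_2$. With $\theta_i=\sigma_i\theta(v)$ we have
$$F=\sum_i u_i\beta(\theta_i),$$
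where $\beta(x)$ has degree between $1$ and $n-1$ and its coefficients are linear forms in the $a_k$.

The functions $a_0,\theta_1,\dots,\theta_n$ are algebraically independent. Each $a_k$ is a polynomial in them that is symmetric in the $\theta_i$. If $F$ were affine, it would be symmetric too. Exchanging $\theta_1$ and $\theta_2$ would give $\beta(\theta_1)=\beta(\theta_2)$, and then all the $\beta(\theta_i)$ would be equal by symmetry. This is impossible for a nonconstant polynomial of degree less than $n$.

So the derivative $\partial F$ in the direction of some monomial $h$ is a nonconstant analytic function. We may assume that $\mathcal A$ is a residue class modulo some $q$. Then $q\,\partial F\notin\mathbb Z$ almost everywhere.

Replace $f$ by $f+jqh$ and average over $0\le j<J$. For fixed $J$, the boundary terms and the change in $w$ contribute $o(H^{n+1})$. Also
$$HF\big((f+jqh)/H\big)=HF(f/H)+jq\,\partial F(f/H)+O_{J,q}(1/H).$$
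Hence the upper limit of $H^{-n-1}$ times the absolute value of the sum is
$$\ll\int_\Omega\Big|\frac1J\sum_{0\le j<J}\mathbf e\big(jq\,\partial F(v)\big)\Big|\,dv .$$
This tends to $0$ as $J\to\infty$, by dominated convergence. ∎

Let $\psi\in C_c(\mathcal Y)$, and let $\bar\psi$ be its average over the torus fibres. For nonempty $\mathcal F(M)$, fix a basis $1,\omega_1,\dots,\omega_{n-1}$ of $M$. For $f=Hv\in\mathcal F(M)$, the vectors $H^{-1}\sigma(\omega_i)\in A/\mathbb R$ depend only on $v$. Therefore
$$\psi(\operatorname{grid}f)=\Psi(v,t),\qquad t=\big(\lambda(\sigma\omega_i)\big)_i\in(\mathbb R/\mathbb Z)^{n-1},$$
for a continuous function $\Psi$ independent of $H$.

Approximate $\Psi$ uniformly by finite sums $\sum_kw_k(v)\mathbf e(k\cdot t)$. For $k\ne0$, the phase $k\cdot t$ is a constant plus $HF(v)$, with $F$ as in Lemma 4.2. So only $k=0$ contributes to the limit. Summing over $M$ gives
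$$\lim_{H\to\infty}\frac1{H^{n+1}}\sum_{f\in\mathcal F_m\cap H\Omega}\psi(\operatorname{grid}f)=d(\mathcal F_m)\int_\Omega\int\bar\psi(\Phi_vL)\,d\nu_m(L)\,dv.\tag{5}$$

### 4.3. From forms to fields

Let $\mathcal B$ be the set of $v\in[-1,1]^{n+1}$ with $\Delta(v)\ne0$ and signature $(r,s)$. Let $\tau(v)$ be the number of distinct forms $\pm v^\gamma$ in $\mathcal B$, for $\gamma\in\mathrm{GL}_2(\mathbb Z)$. By (F), on the set $|\Delta|\ge\varepsilon$ the function $\tau$ is bounded, and it is locally constant outside finitely many hyperplanes.

Suppose $f\in\mathcal F_m\cap H\mathcal B$ and $|\Delta(f/H)|\ge\varepsilon$. Then $|D_K|\ge\varepsilon H^{2n-2}/m^2$, and $n-1>\lceil n/2\rceil$. Apply Lemma 2.1 with $R=\mathcal O_K$, and then Lemma 2.2(i). For large $H$, exactly $\tau(f/H)$ members of $\mathcal F_m\cap H\mathcal B$ define the field $K$.

The limiting proportion of forms with $|\Delta(f/H)|<\varepsilon$ tends to zero with $\varepsilon$. Exhaust the rest of $\mathcal B$ by cubes as in §4.2 on which $\tau$ is constant, and weight each form by $1/\tau$. By (2),
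$$|\mathcal K_m(H)|\sim d(\mathcal F_m)\,H^{n+1}\int_{\mathcal B}\frac{dv}{\tau(v)}.$$
By (5), the limit $\mu_m$ exists and is the probability measure given by
$$\mu_m(\psi)=\mathbb E\int\bar\psi(\Phi_vL)\,d\nu_m(L).$$
Here $\mathbb E$ averages over $v\in\mathcal B$, with density proportional to $1/\tau$, and over markings. This average does not depend on $m$.

By (4), the inner integral tends to the Haar integral of $\psi$ for each $v$ and each marking. Dominated convergence proves Theorem B.

For Theorem A, use the squarefree version and choose $m$ with $\mu_m(U)>0$. Then $\gg H^{n+1}$ fields in $\mathcal K_m(H)$ have their shape, or one of their grids, in $U$. They satisfy $|D_K|\ll H^{2n-2}$, and $\frac{n+1}{2n-2}=\frac12+\frac1{n-1}$. ∎

## 5. Many orders of small discriminant

Let $n\ge6$, so that $\kappa_n\le n-3$. Fix $\kappa$ with $\kappa_n<\kappa<n-2$. Fix a closed cube $\Omega\subset[-1,1]^{n+1}$ of positive volume on which $a_0\Delta\ne0$ and the signature is $(r,s)$. Implied constants may now depend on $\kappa$ and $\Omega$.

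An order $R$ is *locally monogenic* if each $R\otimes\mathbb Z_\ell$ is generated by one element as a $\mathbb Z_\ell$-algebra.

**Proposition 5.1.** *For large $H$ there is a set $\mathcal G\subset V_n(\mathbb Z)\cap H\Omega$ with $|\mathcal G|\gg H^{\kappa+2}/\log H$, such that every $f\in\mathcal G$ has the following properties.*

1. *It has group $S_n$ and has no triple root modulo any prime.*
2. *The order $R_f$ lies in a locally monogenic order $R_f'$ with $|\operatorname{disc}R'_f|\asymp H^{2\kappa}$.*

We use the uniform Ekedahl sieve of Browning and Heath-Brown [BHB, Lemma 2.1], in the following form. Let $G_1,\dots,G_k\in\mathbb Z[t_0,\dots,t_n]$ have no common factor, bounded degrees, and coefficients of size at most $E$. For $T,E\ge2$, the number of integer vectors $|t|\ll T$ for which all the $G_i(t)$ share a prime factor greater than $T$ is $O(T^n\log(TE))$.

*Proof.* Put
$$P=H^{n-1-\kappa},\qquad T=HP^{-3/(n+1)}=H^{(3\kappa-2n+4)/(n+1)}.$$
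Then $T<H<P$, and $T$ is a positive power of $H$. Corollary 3.2(b) gives $\gg P^2/\log P$ pairs $(p,z)$, with $P<p\le2P$, for which $\Lambda_{p,z}$ has a basis $h_0,\dots,h_n$ of height $O(P^{3/(n+1)})$. Fix such a pair. All estimates below are uniform in the pair.

Write $f=\sum t_ih_i$. The basis has determinant $\pm p^3$, so the matrix $P^{-3/(n+1)}(h_i)$ and its inverse are bounded. Hence $f\in H\Omega$ for all $t$ in some cube $\mathcal Q$ of side $\asymp T$, on which $|t|\ll T$. The map $t\mapsto f$ is a bijection modulo every integer prime to $p$.

*Local conditions.* At every prime we require that $f$ have no triple root. At primes $\ell\le n$ we also require $\ell\nmid a_0$. At three fixed primes greater than $n$ we require $f(x)$ to be separable, with factorization types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$. These force the group to be $S_n$.

The forms with a triple root form a closed subset of $\mathbb A^{n+1}_{\mathbb Z}$ of codimension two in every fibre. Hence the local densities $\rho_\ell$ of our conditions in $V_n(\mathbb F_\ell)$ satisfy $\rho_\ell=1-O(\ell^{-2})$. Each is positive, so $\rho=\prod\rho_\ell>0$.

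For fixed $Z$, a proportion at least $\rho-o(1)$ of the integer points of $\mathcal Q$ satisfy the conditions at all $\ell\le Z$. A proportion $O(1/Z)$ fail at some prime $Z<\ell\le T$.

For $\ell>T$, write the equations of the triple-root locus as polynomials in $t$. Their coefficients are $H^{O(1)}$. They have no common nonconstant factor, because the locus has codimension two. They have no common prime factor, because the reduction of $\Lambda_{p,z}$ modulo any prime, including $p$, contains a form with no triple root. By the Ekedahl sieve, a proportion $O(\log H/T)$ fail at some $\ell>T$.

Taking $Z$ large, we obtain $\gg T^{n+1}$ forms with property 1.

*The order.* Since $0<|a_0|\le H<p$, we have $R_f\otimes\mathbb Z_p=\mathbb Z_p[x]/(f)$ and $z\ne\infty$. Lift $z$ to an integer. It is a root of multiplicity exactly two modulo $p$. Hensel's lemma gives $f=a_0gh$ over $\mathbb Z_p$, with $g,h$ monic, $g\equiv(x-z)^2\pmod p$, and $h(z)$ a unit.

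Since $p^2\mid f(z)$, we have $p^2\mid g(z)$. So $\xi=(x-z)/p$ is integral in $\mathbb Q_p[x]/(g)$. Define $R'_f$ to agree with $R_f$ away from $p$, and put
$$R'_f\otimes\mathbb Z_p=\mathbb Z_p[\xi]\times\mathbb Z_p[x]/(h).$$
Then $[R_f':R_f]=p$, so $|\operatorname{disc}R_f'|\asymp H^{2n-2}/P^2=H^{2\kappa}$.

As $p>2n$, there is an integer $c$ such that the characteristic polynomial of $\xi+c$ is coprime to $h$ modulo $p$. Then $(\xi+c,x)$ generates $R_f'\otimes\mathbb Z_p$.

For $\ell\ne p$, some $\Gamma$-translate of $f$ has leading coefficient prime to $\ell$. We imposed this for $\ell\le n$. For $\ell>n$ it holds because $f$ cannot vanish on all of $\mathbb P^1(\mathbb F_\ell)$. So $R_f\otimes\mathbb Z_\ell$ is monogenic, and property 2 holds.

*The count.* A given $f$ arises from $O(1)$ pairs $(p,z)$, because $p>H$ divides $\Delta(f)$ and $z$ is a root of $f$ modulo $p$. Hence
$$|\mathcal G|\gg\frac{P^2\,T^{n+1}}{\log P}\asymp\frac{H^{\kappa+2}}{\log H}.\qquad∎$$

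To pass from orders to fields we use a weighted count, as in [P2].

**Lemma 5.2.** *For $X\ge2$, a field $K$ of degree $n$ contains $O\big((X/|D_K|)^{1/2}(\log X)^{n^2}\big)$ locally monogenic orders of absolute discriminant at most $X$, uniformly in $K$.*

*Proof.* Let $S$ be a monogenic order in $\mathcal O_\ell=\mathcal O_K\otimes\mathbb Z_\ell$. An element $\xi\in S$ generates $S$ exactly when $\det(1,\xi,\dots,\xi^{n-1})$, computed in a basis of $S$, is a unit. This determinant is a polynomial of degree less than $n^2$ in the coordinates of $\xi$, and it is a unit somewhere. So the generators form a proportion at least $\epsilon_\ell=\max(\ell^{-n},1-n^2/\ell)$ of $S$.

Different orders have disjoint sets of generators. Taking Haar measure in $\mathcal O_\ell$ gives $\sum_S[\mathcal O_\ell:S]^{-1}\le\epsilon_\ell^{-1}$. The orders $R$ being counted are determined by their completions at the primes $\ell\le X$. Therefore
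$$\sum_R[\mathcal O_K:R]^{-1}\le\prod_{\ell\le X}\epsilon_\ell^{-1}\ll(\log X)^{n^2}.$$
Each index is at most $(X/|D_K|)^{1/2}$, and the lemma follows. ∎

*Proof of Theorem C(a).* Suppose $f,g\in\mathcal G$ and $R'_f\cong R'_g$. Since $\kappa>\lceil n/2\rceil$, Lemmas 2.1 and 2.2(ii) give $g=\pm f^\gamma$ with $\gamma\in\mathrm{GL}_2(\mathbb Z)$, once $H$ is large. By (F), there are $O(1)$ such $g$ for each $f$.

We thus have $\gg H^{\kappa+2}/\log H$ nonisomorphic locally monogenic orders of absolute discriminant at most $X\asymp H^{2\kappa}$. Lemma 5.2 gives
$$\sum_{|D_K|\le X}|D_K|^{-1/2}\gg X^{1/\kappa}(\log X)^{-n^2-1},$$
where the sum is over $S_n$-fields of signature $(r,s)$.

If $N(Y)\ll Y^\beta$ for all $Y$, with $\beta>\frac12$, then partial summation bounds the left side by $O(X^{\beta-1/2})$. So $\beta\ge\frac12+\frac1\kappa$. Let $\kappa\to\kappa_n$. ∎

## 6. Different forms rarely define the same field

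In this section $n\ge1000$, and **every $O(1)$ in an exponent is bounded by an absolute constant**. Constants implied by $\ll$ may still depend on $n$ and $\Omega$.

A *pair* $(\theta,\eta)$ consists of two elements of an $S_n$-field $K$ that are roots of primitive irreducible forms $f,g\in V_n(\mathbb Z)\cap H\Omega$. We count pairs up to isomorphism. All conjugates of $\theta$ and $\eta$ are bounded, because $a_0\ne0$ on $\Omega$.

**Proposition 6.1.** *The number of forms $f$ occurring in a pair with $\eta\notin\mathrm{PGL}_2(\mathbb Q)\theta$ is $\ll H^{n/2+O(1)}$.*

The bound $o(H^{n+1})$ is proved in [A+]. That is not enough here, because $\mathcal G$ is very sparse. Following [EV] and [LT], we recover a pair from traces of monomials. Our elements are not algebraic integers, so we count the traces through their polar parts.

**Lemma 6.2.** *For $0\le i,j\le n$, consider the arrays $\big(\operatorname{Tr}\theta^k\eta^l\big)_{0\le k\le i,\ 0\le l\le j}$.*

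(a) *All pairs together give $\ll H^{2(i+j)+3}$ arrays.*

(b) *Let $F\in\mathbb Z[x,y]$ be irreducible, of degree between $1$ and $14$ in each variable, and of height $\|F\|\ll H^{6300/n}$. The pairs with $F(\theta,\eta)=0$ give $\ll H^{i+j+O(1)}$ arrays.*

*Proof.* (a) Let $\mathfrak b,\mathfrak c$ be the denominator ideals of $\theta,\eta$. Their norms are at most $H$, and we fix these two norms. Next fix the isomorphism class of the ring
$$\widehat{\mathcal O}=\prod_{\ell\mid N(\mathfrak{bc})}\mathcal O_K\otimes\mathbb Z_\ell,$$
and identify it with a fixed model. The number of étale $\mathbb Q_\ell$-algebras of degree $n$ is bounded in terms of $n$, so there are $\ll_\varepsilon H^\varepsilon$ classes. By the divisor bound, there are $\ll_\varepsilon H^\varepsilon$ choices for the ideals $\mathfrak b\widehat{\mathcal O}$ and $\mathfrak c\widehat{\mathcal O}$. Fix them, with generators $\pi$ and $\pi'$. So far we have made $\ll H^3$ choices.

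Put $u=\pi\theta$ and $w=\pi'\eta$, which lie in $\widehat{\mathcal O}$. The ideal $\mathfrak q=\pi^i\pi'^j\widehat{\mathcal O}$ has index at most $H^{i+j}$. The classes of $u$ and $w$ modulo $\mathfrak q$ determine
$$\theta^k\eta^l=u^kw^l\pi^{-k}\pi'^{-l}\pmod{\widehat{\mathcal O}}\qquad(k\le i,\ l\le j).$$
These monomials are integral at all other primes, so their traces are determined modulo $\mathbb Z$. The traces are also bounded in absolute value. This leaves boundedly many arrays for each choice of $(u,w)$ modulo $\mathfrak q$, and proves (a).

(b) The curves $F=0$ and $F_y=0$ meet in at most $2\cdot14^2<n$ points. The point $(\theta,\eta)$ has $n$ conjugates, so $F_y(\theta,\eta)\ne0$.

Let $d=\deg_xF$ and $e=\deg_yF$. After the same $\ll H^3$ choices, put
$$G(U,W)=\pi^d\pi'^eF(U/\pi,W/\pi')\in\widehat{\mathcal O}[U,W],\qquad\vartheta=G_W(u,w).$$
The ideal $\vartheta\widehat{\mathcal O}$ is generated by the nonzero integral ideal $\mathfrak b^d\mathfrak c^{e-1}F_y(\theta,\eta)$ of $\mathcal O_K$. That ideal has norm $\ll H^{28}\|F\|^n\ll H^{O(1)}$.

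Fix the ideal $\vartheta\widehat{\mathcal O}$, the class of $w$ modulo $\vartheta\pi\pi'$, and the class of $u$ modulo $\vartheta\mathfrak q$. There are $\ll H^{i+j+O(1)}$ choices. If $(u',w')$ comes from another pair with the same data, Taylor expansion gives
$$0=G(u',w')\equiv G(u,w')=(w'-w)\,\vartheta\,(1+\pi\pi'\zeta)\pmod{\vartheta\mathfrak q}$$
for some $\zeta\in\widehat{\mathcal O}$. Now $\vartheta$ is not a zero divisor, and $\pi\pi'$ is nilpotent modulo $\mathfrak q$. So $w'\equiv w\pmod{\mathfrak q}$. We conclude as in (a). ∎

*Proof of Proposition 6.1.* Consider the $225$ monomials $\theta^k\eta^l$ with $0\le k,l\le14$.

**Case 1: they are linearly independent over $\mathbb Q$.** Let $W$ be their span. We use the linear Kneser theorem of Hou, Leung and Xiang [HLX]. For a number field $K$ with no intermediate fields, it says that nonzero $\mathbb Q$-subspaces satisfy
$$\dim W_1W_2\ge\min(n,\ \dim W_1+\dim W_2-1),$$
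where $W_1W_2$ is the span of the products.

Hence $W^t=K$ for $t=\lceil n/224\rceil$. So $K$ has a basis $u_1,\dots,u_n$ of monomials whose two exponents are at most $14t\le n/16+14$. There are boundedly many choices for the set of exponents.

The matrices $(\operatorname{Tr}u_\alpha u_\beta)$ and $(\operatorname{Tr}\theta u_\alpha u_\beta)$ determine the characteristic polynomial of $\theta$, and hence $\pm f$. Lemma 6.2(a), with $(i,j)=(28t+1,28t)$, bounds the number of $f$ by $\ll H^{n/2+117}$.

**Case 2: they are linearly dependent.** We first find a relation of small height. Take a minimal dependent subset, of size $k\le225$. Its matrix of conjugates has rank $k-1$. The relation is proportional to the vector of signed maximal minors of $k-1$ independent rows.

The absolute multiplicative Weil heights of $\theta$ and $\eta$ are $\ll H^{1/n}$. So each row has projective height $\ll H^{28/n}$, and the primitive integral relation has height $\ll H^{28\cdot224/n}$. By Gelfond's inequality, it has an irreducible factor $F$ with
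$$F(\theta,\eta)=0,\qquad\|F\|\ll H^{6300/n}.$$
There are $\ll H^{O(1)}$ such polynomials $F$. Fix one. We will bound the number of *pairs* on the curve $C:F=0$.

The degrees $d=\deg_xF$ and $e=\deg_yF$ are positive, since $n>14$. They are not both $1$, since $\eta\notin\mathrm{PGL}_2(\mathbb Q)\theta$. Exchanging $\theta$ and $\eta$ if necessary, assume $e\ge2$.

Put $i=\lfloor n/e\rfloor-3d-1\ge0$. Let $\mathcal W\subset\mathbb Q[x,y]$ be the space of polynomials with $\deg_x\le i$ and $\deg_y\le e-1$. It has dimension $e(i+1)$ and injects into the function field $\mathbb Q(C)$. For $h\in\mathcal W$ put
$$E_h=F_yh_x-F_xh_y,$$
so that $dh/dx=E_h/F_y$ on $C$.

Suppose $E_h(\theta,\eta)=0$. Then $E_h$ and $F$ have $n$ common zeros. If they were coprime, Bézout's theorem on $\mathbb P^1\times\mathbb P^1$ would allow at most $e(i+d)+2de<n$. So $F\mid E_h$, and $h$ lies in the constant field of $\mathbb Q(C)$. That field has degree at most $e$ over $\mathbb Q$. It follows that the linear map $\mathcal W\to K$, $h\mapsto E_h(\theta,\eta)$, has rank at least
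$$ei\ge n-e(3d+2)\ge n-616.$$

Let $z_1,\dots,z_n\in C(\mathbb C)$ be the conjugates of $(\theta,\eta)$. Since $F_y(z_\nu)\ne0$, the $x$-coordinates $x_1,\dots,x_n$ are local coordinates on $C^n$ at $\mathbf z=(z_1,\dots,z_n)$. Consider the functions
$$S_{k,l}=\sum_{\nu=1}^nx_\nu^ky_\nu^l\qquad(k\le i,\ l\le e-1).$$
Their Jacobian matrix at $\mathbf z$ consists of the conjugates of the elements $(E_h/F_y)(\theta,\eta)$, for $h=x^ky^l$. So it has rank at least $n-616$.

The $x_\nu$ are distinct, so their elementary symmetric functions are also local coordinates at $\mathbf z$. Adding at most $616$ of them to the $S_{k,l}$ gives a Jacobian of rank $n$. There are boundedly many choices of which ones to add. Their values are ratios $\pm a_k/a_0$, so together they have $\ll H^{617}$ possibilities. By Lemma 6.2(b), the values of the $S_{k,l}$ have $\ll H^{n/e+O(1)}$ possibilities.

Once all these values are fixed, $\mathbf z$ is an isolated solution of a polynomial system in $2n$ variables whose degrees are bounded in terms of $n$. By Bézout's inequality, there are boundedly many isolated solutions. So $C$ carries $\ll H^{n/e+O(1)}$ pairs. Since $e\ge2$, summing over $F$ completes the proof. ∎

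*Proof of Theorem C(b).* Let $C_0$ be the absolute constant in the exponent of Proposition 6.1. Choose $n_0\ge1000$ so that $n/2+C_0<(2n+2)/3$ for all $n\ge n_0$. For such $n$ we have $\kappa+2>(2n+2)/3$, so Proposition 6.1 accounts for only $o(|\mathcal G|)$ members of $\mathcal G$.

Let $f$ be any other member. If $g\in\mathcal G$ defines the same field, then its root is a rational Möbius transform of the root of $f$. By Lemma 2.2(ii) and (F), there are boundedly many such $g$.

All these fields have $|D_K|\le|\operatorname{disc}R_f'|\le C_1H^{2\kappa}$ for a constant $C_1$. Hence, for every large $H$,
$$N(C_1H^{2\kappa})\gg H^{\kappa+2}/\log H .$$
That is, $N(X)\gg X^{\frac12+\frac1\kappa}/\log X$ for all large $X$. Taking $\kappa$ close enough to $(2n-4)/3$ proves the theorem. ∎
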